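\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\RM{\mathbb{R}}
\def\CM{\mathbb{C}}
\def\SM{\mathbb{S}}
\def\RP{\mathbb{RP}}
\def\SO{\mathrm{SO}}
\def\dd{\mathrm{d}}
\def\cL{\mathcal{L}}
\def\cH{\mathcal{H}}
\def\cZ{\mathcal{Z}}
\def\f{\varphi}
\def\lr{\,\lrcorner\,}

\newtheorem{epr}{Proposition}[section]
\newtheorem{ath}[epr]{Theorem}
\newtheorem{elem}[epr]{Lemma}
\newtheorem{ecor}[epr]{Corollary}
\theoremstyle{definition}
\newtheorem{ede}[epr]{Definition}
\newtheorem{ere}[epr]{Remark}
\newtheorem{exe}[epr]{Example}
\numberwithin{equation}{section}

\title[Killing tensors of every rank]{Killing tensors of every rank on real-analytic two-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $p$ the two-sphere and the projective plane carry real-analytic Riemannian metrics whose algebra of Killing tensors is generated by the metric and one Killing $p$-tensor. The geodesic flows of these metrics are integrable by a polynomial of degree $p$, and by none of lower degree. The metrics depend on arbitrarily many parameters, are not Zoll, and can be obtained by deforming any generic Killing tensor of the round sphere. The proof turns the deformation problem into a linear one on a complex threefold and recovers the metric from a family of holomorphic discs.

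\medskip
\noindent 2020 {\it Mathematics Subject Classification}: 53C22, 37J35, 53C28, 53D25.

\smallskip
\noindent {\it Keywords}: Killing tensors, conformal Killing tensors, integrable geodesic flows, holomorphic discs.
\end{abstract}

\maketitle

\section{Introduction}

Killing $p$-tensors are the first integrals of the geodesic flow which are homogeneous polynomials of degree $p$ in the velocities. They form an algebra under the symmetric product. Most of the standard examples, like those collected by Heil, Moroianu and Semmelmann in \cite[Section 4]{hms}, have rank $2$ or are products of Killing tensors of rank at most $2$. A basic question is whether a compact manifold can have a Killing tensor of high rank and no Killing tensors of lower rank, apart from the powers of the metric.

This question has a long history on surfaces, where a single Killing tensor makes the geodesic flow integrable (cf. \cite{bkf}, \cite{bmmt}, \cite{burns}). Surfaces of negative Euler characteristic have no non-trivial Killing tensors, cf. \cite{kozlov}, \cite{kolo} and \cite[Corollary 6.7]{hms}. On the sphere, the ranks $1$ and $2$ are classified \cite{kolo}. Real-analytic examples of rank $3$ and $4$ come from the Goryachev--Chaplygin and Kovalevskaya tops \cite{bkf}, and further families were found in \cite{seli}, \cite{hs} and \cite{dm}.

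For higher ranks the main known result is due to Kiyohara \cite{kiyohara}. He constructed smooth metrics on $\SM^2$ with Killing tensors of any rank, and Matveev \cite{matveev} proved that they have no non-trivial Killing tensors of lower rank. These metrics are Zoll, i.e. all their geodesics are closed, and they are not analytic. There are also Zoll metrics of revolution with higher rank Killing tensors (e.g. \cite{valent}, \cite{dmps}), but these have a Killing vector field. To the best of our knowledge, no real-analytic metric on $\SM^2$ was known whose first non-trivial Killing tensor has rank $5$ or more.

In this article we show that there is no bound on the rank in the analytic category. {\em For every $p$, there are real-analytic metrics $g$ on $\SM^2$ and on $\RP^2$, arbitrarily close to the round one, whose algebra of Killing tensors is the polynomial algebra $\RM[g,K]$, with $K$ of rank $p$} (Corollary \ref{every}). Their geodesic flows have invariant tori with dense orbits.

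Such metrics are abundant. Start with any generic Killing tensor $P$ of the round projective plane. If $P$ survives a deformation of the metric, then the Funk transform of the first variation is constant along the level curves of $P$. The polynomial variations with this property form an infinite-dimensional space. Our main result, Theorem \ref{main}, says that all variations in a subspace of finite codimension are tangent to actual families of metrics with a Killing tensor. As a consequence, every generic Morse function on $\RP^2$ describes the Liouville foliation of such a metric (Corollary \ref{foliation}).

The proof rests on a simple observation. If $\alpha$ is the Liouville form and $F$ is the function defined by a symmetric tensor, the Killing equation reads $\dd F\wedge\dd\alpha=0$. This is linear in $\alpha$ when $F$ is kept fixed. We deform $\alpha$ linearly on a complexification of the unit tangent bundle, at the price of losing the fibration over the surface. We then recover the fibres as boundaries of holomorphic discs.

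Several ideas are borrowed from other contexts. The Funk transform plays a similar role in Guillemin's theorem on Zoll deformations \cite{guillemin}. LeBrun and Mason \cite{lm} reconstructed Zoll metrics from holomorphic discs, and the disc bundle used below is the twistor space of \cite{bp}. Linearization by fixing a fibration is reminiscent of Verbitsky's degenerate twistor deformations \cite{verbitsky}, and of the hodograph method for the quasi-linear systems studied in \cite{bm}.

\section{Preliminaries}

Let $(M,g)$ be a compact connected oriented surface with unit tangent bundle $U$, Liouville form $\alpha$ and geodesic vector field $X$. Then $X$ is the Reeb field of $\alpha$, and every function $u$ on $U$ satisfies
\begin{equation}\label{reeb}
\dd u\wedge\dd\alpha\;=\;X(u)\,\alpha\wedge\dd\alpha\ .
\end{equation}
We denote by $v_\theta$ the rotation of $v$ by the angle $\theta$, and we put $B(x,v):=(x,-v)$. Every function on $U$ has a Fourier decomposition $u=\sum u_j$, with $u_j(x,v_\theta)=e^{ij\theta}u_j(x,v)$. Each $u_j$ can be viewed as a section of a complex line bundle over $M$. The {\em degree} of $u$ is the supremum of the numbers $|j|$ with $u_j\neq0$.

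By restriction to $U$, symmetric $p$-tensors correspond bijectively to real functions $F$ of degree at most $p$ with $F\circ B=(-1)^pF$. We say that such functions have {\em type $p$}. The symmetric product becomes, up to normalization, the product of functions, and the trace-free part of $F$ is $F_p+F_{-p}$. By \eqref{reeb}, $F$ is a Killing tensor if and only if
\begin{equation}\label{killing}
\dd F\wedge\dd\alpha\;=\;0\ .
\end{equation}

We have $X=X_++X_-$, where $X_\pm$ shifts the Fourier index by $\pm1$. For $k\ge1$, the equation $X_+u_k=0$ says that $u_k+\overline{u_k}$ is a trace-free conformal Killing tensor (cf. \cite[Lemma 3.3]{hms}). Its solutions correspond to the holomorphic sections of the $k$-th power of the tangent bundle \cite{kolo}. On the sphere they form a complex vector space of dimension $2k+1$.

\begin{elem}\label{dependent}
Let $F$ be a smooth function of degree $p\ge1$ on $U$. Assume that the section $F_{-p}$ has finitely many zeros, and that at least one of them is non-degenerate. Then every smooth complex function $G$ of finite degree with $\dd G\wedge\dd F=0$ is a polynomial in $F$.
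\end{elem}
\begin{proof}
Assume $G\neq0$, and let $-k$ be its lowest Fourier index. In a local trivialization we write $F_{-p}=fe^{-ip\theta}$ and $G_{-k}=\gamma e^{-ik\theta}$. The lowest Fourier component of $\partial_\theta\lr(\dd G\wedge\dd F)=0$ gives $p\,f\,\dd\gamma=k\,\gamma\,\dd f$. Hence the function $\gamma^pf^{-k}$, which is well defined on the connected set $\{f\neq0\}\subset M$, is a non-zero constant.

Since $\gamma$ is bounded near the zeros of $f$, we get $k\ge0$. Comparing winding numbers around a non-degenerate zero shows that $p$ divides $k$. Thus $\gamma=cf^{k/p}$ for some $c\in\CM$. The function $G-cF^{k/p}$ satisfies the same hypotheses as $G$, and either vanishes or has a larger lowest index. This index cannot be positive, so the procedure stops after finitely many steps.
\end{proof}

From now on $U$ is the unit tangent bundle of the round sphere $(\SM^2,g_0)$. With $\ell:=x\times v$, the frame $(x,v,\ell)$ identifies $U$ with $\SO(3)$. We have $\alpha=v\cdot\dd x$ and $v_\theta=\cos\theta\,v+\sin\theta\,\ell$. The flow of $X$ is $2\pi$-periodic, with quotient map $\ell:U\to\SM^2$. Its time $\pi$ map is the lift $A(x,v):=(-x,-v)$ of the antipodal map. Note that $A$ preserves $\alpha$ and $\ell$, and reverses the rotation of the fibres. By a {\em polynomial} on $U$ we mean a polynomial in the entries of $x$ and $v$.

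The Killing $p$-tensors of $g_0$ are the functions $P(\ell)$, where $P$ is a real homogeneous polynomial of degree $p$ on $\RM^3$, cf. \cite{thompson}.

\begin{ede}
The Killing $p$-tensor $P$ is called {\em simple} if $P$ has exactly $2p$ distinct zeros on the conic $\{\ell\cdot\ell=0\}\subset\mathbb{CP}^2$.
\end{ede}

Here and below the dot denotes the complex bilinear scalar product.

\begin{exe}\label{simple}
Consider $P=\mathrm{Re}\,(\ell_1+i\ell_2)^p$. We parametrize the conic by $\ell_1+i\ell_2=s^2$, $\ell_1-i\ell_2=-t^2$ and $\ell_3=st$. Then $2P=s^{2p}+(-1)^pt^{2p}$, so $P$ is simple. Since simplicity is a Zariski open condition, the simple tensors are open and dense among the Killing $p$-tensors of $g_0$.
\end{exe}

Next we describe the complexification of $U$. Let $\Sigma:=\{x\in\CM^3\mid x\cdot x=1\}$ and
$$
\cZ\;:=\;\{(x,\zeta)\in\Sigma\times\CM^3\mid x\times\zeta=i\zeta\}\ .
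$$
This is a line bundle over $\Sigma$, hence a smooth affine threefold. We denote its zero section by $D$, and we embed $U$ into $\cZ$ by $\zeta:=v-i\ell$. This embedding extends to an isomorphism $\SO(3,\CM)\cong\cZ\setminus D$. Polynomial functions, forms and vector fields on $U$ thus extend to algebraic ones on $\cZ\setminus D$.

The involutions $B$ and $A$ extend to $\cZ$ by
$$
B(x,\zeta):=(x,-\zeta),\qquad A(x,\zeta):=(-\bar x,-\bar\zeta)\ .
$$
The first is holomorphic and the second is antiholomorphic. A holomorphic function or form $\omega$ is called {\em $A$-real} if $A^*\omega=\bar\omega$. A holomorphic vector field is called $A$-real if its flow for real times commutes with $A$.

Every $(x,v)\in U$ determines a holomorphic chart $(z_1,z_2,w)$ of $\cZ$ around the fibre over $x$. For $y\in\Sigma$ close to $x$, let $\rho_y\in\SO(3,\CM)$ be the rotation about $x\times y$ which maps $x$ to $y$. The coordinates of $(y,\zeta)$ are defined by
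$$
z_1=y\cdot v,\qquad z_2=y\cdot\ell,\qquad \zeta=w\,\rho_y(v-i\ell)\ .
$$
These charts have the following properties.
\begin{enumerate}
\item[(C1)] $U=\{z\in\RM^2,\ |w|=1\}$, $D=\{w=0\}$ and $B(z,w)=(z,-w)$.
\item[(C2)] Replacing $v$ by $v_\tau$ rotates $z$ and multiplies $w$ by $e^{-i\tau}$.
\item[(C3)] In the charts of $(x,v)$ and $A(x,v)$, the map $A$ is given by $(z_1,z_2,w)\mapsto(\bar z_1,-\bar z_2,\bar w)$.
\end{enumerate}
The same formulas define a chart for every point of $\SO(3,\CM)$.

The Fourier component $u_j$ of a polynomial is $w^j$ times a holomorphic function of $z$. Hence a polynomial of degree at most $p$ (in the above sense) has a pole of order at most $p$ along $D$. In particular, for $F=P(\ell)$ we have
\begin{equation}\label{pole}
w^pF\;=\;f(z)+O(w),\qquad f\;:=\;P\bigl(-\tfrac i2\,\rho_y(v+i\ell)\bigr)\ .
\end{equation}
The map $y\mapsto[\rho_y(v+i\ell)]$ is a submersion from $\Sigma$ to the conic, and restricts to a diffeomorphism on $\SM^2$. So if $P$ is simple, then $f$ and $\dd f$ have no common zero, and $F_{-p}$ has exactly $2p$ zeros on $\SM^2$, all non-degenerate.

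\begin{ede}
An algebraic $1$-form $\omega$ on $\cZ\setminus D$ is called {\em admissible} if it has at most a simple pole along $D$, is $A$-real, and satisfies $B^*\omega=-\omega$.
\end{ede}

The Liouville form $\alpha$ is admissible.

\section{Infinitesimal deformations on the round sphere}

For the rest of the paper we fix a simple Killing $p$-tensor $P$ and we put $F:=P(\ell)$.

By uniformization, every deformation of $g_0$ is conformal up to diffeomorphisms. After rescaling the unit vectors, the Liouville form of $(1+\varepsilon h)^2g_0$ becomes $(1+\varepsilon h)\alpha$. By \eqref{killing}, the function $F+\varepsilon\dot F$, with $\dot F$ of type $p$, is a Killing tensor to first order if and only if
\begin{equation}\label{linearized}
\dd F\wedge\dd(h\alpha)+\dd\dot F\wedge\dd\alpha\;=\;0\ .
\end{equation}
We define a polynomial vector field $Y$ on $U$ by
\begin{equation}\label{Y}
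\dd u\wedge\dd F\wedge\alpha\;=\;Y(u)\,\alpha\wedge\dd\alpha\ .
\end{equation}
Then \eqref{linearized} is equivalent to
\begin{equation}\label{XY}
X\dot F\;=\;Yh\ .
\end{equation}
The field $Y$ commutes with $X$ and with $A$, and $B^*Y=(-1)^{p+1}Y$. If $h$ is a function on $\SM^2$, then $Yh=\pm\,\partial_\theta F\cdot\dd h(\ell)$, so $Yh$ has degree at most $p+1$.

Let $\hat h$ denote the average of $h$ along the flow of $X$. As a function of $\ell$, this is the Funk transform of $h$. It multiplies the spherical harmonics of even degree by non-zero constants, so it is bijective on even polynomials (cf. \cite{guillemin}).

Averaging \eqref{XY} gives $Y\hat h=0$, i.e. $\dd\hat h\wedge\dd F=0$. If $h$ is a polynomial, Lemma \ref{dependent} shows that $\hat h$ is a polynomial in $F$. Thus the only even polynomials $h$ along which $P$ can be deformed are the elements of
$$
\cH\;:=\;\{h\ \text{real even polynomial on}\ \SM^2\mid \hat h=\Psi(F)\ \text{for some}\ \Psi\in\RM[t]\}\ .
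$$
Every $\Psi$ occurs if $p$ is even, and every even $\Psi$ occurs if $p$ is odd. In particular $\cH$ is infinite-dimensional.

We now show that \eqref{XY} can be solved for all $h\in\cH$. The reason is that every trace-free conformal Killing tensor on the round projective plane is the trace-free part of a Killing tensor.

\begin{elem}\label{reduce}
Let $u$ be a real $A$-invariant polynomial on $U$ with $u\circ B=(-1)^pu$. If $Xu$ has degree at most $p+1$, then there is a real polynomial $G=G(\ell)$ such that $u+G$ has type $p$.
\end{elem}
\begin{proof}
Let $k$ be the degree of $u$ and assume $k>p$. By parity $k\ge p+2$, so $X_+u_k=(Xu)_{k+1}=0$. The map $s\mapsto\overline{s\circ A}$ is an antilinear involution of the kernel of $X_+$ in Fourier index $k$. Its fixed space has real dimension $2k+1$ and contains $u_k$.

This fixed space also contains the top component $H(\frac i2\zeta)$ of $H(\ell)$, for every real harmonic homogeneous polynomial $H$ of degree $k$. Such polynomials form a space of dimension $2k+1$, and are determined by their restrictions to the complex null cone. Hence $u_k$ is the top component of some $H(\ell)$. Since $u-H(\ell)$ is real, it has degree less than $k$. It satisfies the same hypotheses as $u$, so we conclude by induction.
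\end{proof}

The next result uses a vector field on $\cZ$ to move the variation of $F$ into the variation of the Liouville form.

\begin{epr}\label{linear}
There is a subspace $\cH_0\subset\cH$ of finite codimension with the following property. For every $h\in\cH_0$ there is an algebraic vector field $V$ on $\cZ$ which is tangent to $D$, $B$-invariant and $A$-real, such that $V(F)$ is real on $U$ and the form
$$
\beta\;:=\;h\alpha-\cL_V\alpha
$$
is admissible and satisfies $\dd F\wedge\dd\beta=0$.
\end{epr}
\begin{proof}
Let $h\in\cH$. Since the flow of $X$ is periodic, there is a unique real polynomial $S$ with zero average along the flow such that $XS=h-\hat h$. It is $A$-invariant and $B$-odd. We have $X(YS)=Y(h-\hat h)=Yh$, so Lemma \ref{reduce} applies to $u=YS$. We obtain a real polynomial $G(\ell)$ such that
$$
\dot F\;:=\;YS+G
$$
has type $p$. This function is $A$-invariant and solves \eqref{XY}. The pairs $(h,G)$ for which $YS+G$ has type $p$ form a real vector space, which projects onto $\cH$.

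We now view $P$ as a function on the affine quadric $\{\ell\cdot\ell=1\}$. We claim that it has finitely many critical points. Indeed, a curve of critical points would be a multiple component of some level set $\{P=a\}$. Its closure in the projective quadric would meet the conic at infinity in a multiple zero of $P$, and this is excluded.

Consequently the ideal $J$ formed by the derivatives of $P$ along algebraic vector fields has finite codimension in the coordinate ring of the quadric. We define $\cH_0$ as the projection to $\cH$ of the space of pairs $(h,G)$ with $G\in J$. It has finite codimension. From now on we consider such a pair.

Let $\mathcal T$ be the sheaf of algebraic vector fields on $\cZ$ which are tangent to $D$, and consider the morphism of coherent sheaves
\begin{equation}\label{sheaf}
\mathcal T\;\longrightarrow\;\mathcal O(pD),\qquad V\longmapsto V(F)\ .
\end{equation}
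The function $\dot F$ is a global section of $\mathcal O(pD)$. On $\cZ\setminus D$ it lies in the image of \eqref{sheaf}. For the summand $YS$ this follows from \eqref{Y}, which is linear in $\dd F$. For the summand $G\in J$ it follows by lifting a vector field from the quadric to $\ker\alpha$.

Along $D$ the morphism \eqref{sheaf} is surjective. Indeed, by \eqref{pole} the restrictions to $D$ of $w^p\cdot w\,\partial_wF$ and $w^p\,\partial_{z_j}F$ are $-pf$ and $\partial_{z_j}f$, and these have no common zero. Thus $\dot F$ is a section of the image sheaf. As $\cZ$ is affine, there is a global section $V$ of $\mathcal T$ with $V(F)=\dot F$. The functions $F$ and $\dot F$ are $A$-real and have the same parity under $B$. By averaging over the group generated by $A$ and $B$, we can therefore assume that $V$ is $B$-invariant and $A$-real.

Since $V$ is tangent to $D$, the form $\cL_V\alpha$ has at most a simple pole, so $\beta$ is admissible. Applying $\cL_V$ to $\dd F\wedge\dd\alpha=0$ gives
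$$
\dd\dot F\wedge\dd\alpha+\dd F\wedge\dd(\cL_V\alpha)\;=\;0\ .
$$
Subtracting this from \eqref{linearized} yields $\dd F\wedge\dd\beta=0$.
\end{proof}

\section{Killing tensors from holomorphic discs}

The form $\alpha+\beta$ solves the Killing equation \eqref{killing} exactly. However, it is not real on $U$ in general, and it need not vanish on the fibres of $U$. In this section we deal with the second problem. We use Bishop's method \cite{bishop} for attaching holomorphic discs to a real submanifold.

\begin{epr}\label{discs}
Let $s$ be a parameter close to $0$ in $\RM^N$. Let $\alpha_s$ be admissible forms, and let $\f_s$ be holomorphic maps from a fixed neighbourhood of $U$ to $\cZ$ which commute with $A$ and $B$. Assume that $\alpha_s$ and $\f_s$ depend analytically on $s$, that $\alpha_0=\alpha$ and $\f_0=\mathrm{id}$, and that
\begin{enumerate}
\item[(a)] $\dd F\wedge\dd\alpha_s=0$,
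\item[(b)] the restrictions of $\f_s^*\alpha_s$ and $\f_s^*F$ to $U$ are real.
\end{enumerate}
Then for small $s$ there are analytic diffeomorphisms $\Gamma_s$ of $U$, depending analytically on $s$, with $\Gamma_0=\mathrm{id}$, such that $\Lambda_s:=\f_s\circ\Gamma_s$ has the following properties.

There is a real-analytic metric $g_s$ on $\SM^2$, and a fibrewise linear identification of $U$ with its unit tangent bundle, for which $\Lambda_s^*\alpha_s$ is the Liouville form and $\Lambda_s^*F$ is a Killing $p$-tensor. The metric and the Killing tensor are invariant under the antipodal map.
\end{epr}
\begin{proof}
We first construct the discs. Fix $(x,v)\in U$ and use its chart. We consider loops in $U$ of the form
$$
\gamma(\theta)\;=\;\bigl(a(\theta),\,e^{i(\theta+b(\theta))}\bigr)\ ,
$$
where $a$ and $b$ are small $\pi$-periodic functions with values in $\RM^2$ and $\RM$. Since $\f_s$ commutes with $B$, we can write
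$$
\f_s(\gamma(\theta))\;=\;\bigl(z(\theta),\,e^{i(\theta+c(\theta))}\bigr)\ ,
$$
where $(z,c)$ is small, $\pi$-periodic and $\CM^3$-valued.

We work in the Banach algebra of absolutely convergent Fourier series. Expanding $\f_s$ in powers of $(a,b)$ shows that $(z,c)$ is an analytic function of $(a,b)$, $(x,v)$ and $s$. For $s=0$ it is equal to $(a,b)$. Let $\Pi_-$ be the projection onto negative Fourier modes, and consider the equations
\begin{equation}\label{bishop}
\Pi_-(z,c)\;=\;0,\qquad \int_0^{2\pi}(a,b)\,\dd\theta\;=\;0\ .
\end{equation}
A real function is determined by its mean and its negative modes, and these can be prescribed arbitrarily. So for $s=0$ the left-hand sides of \eqref{bishop} define a linear isomorphism. By the analytic implicit function theorem and the compactness of $U$, for small $s$ the system \eqref{bishop} has a unique small solution $\gamma=\gamma_{x,v}$. It depends analytically on $(x,v)$ and $s$.

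We put $\Gamma_s(x,v):=\gamma_{x,v}(0)$. This map is analytic and $\Gamma_0=\mathrm{id}$, so it is a diffeomorphism for small $s$. By (C2) and uniqueness, $\gamma_{x,v}(\theta)=\Gamma_s(x,v_\theta)$. In particular $\Gamma_s$ commutes with $B$. By (C3), the loop $\theta\mapsto A\gamma_{x,v}(-\theta)$ solves \eqref{bishop} in the chart of $A(x,v)$. Hence $\Gamma_s$ also commutes with $A$.

By \eqref{bishop}, $z$ and $c$ extend to even holomorphic functions on the unit disc. So the restriction of $\Lambda_s$ to a fibre of $U$ extends to the holomorphic disc
\begin{equation}\label{disc}
w\;\longmapsto\;\bigl(z(w),\,w\,e^{ic(w)}\bigr)\ .
\end{equation}
This disc is $B$-equivariant and meets $D$ only at $w=0$, transversally. These discs depend analytically on the base point.

We now read off the tensors. On every fibre, $\Lambda_s^*F$ extends meromorphically to the disc, with a single pole of order at most $p$ at the origin. So its Fourier indices are at least $-p$. By (b) it is real, and thus it has degree at most $p$. Since $\Lambda_s$ commutes with $B$, it has type $p$.

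Next, choose coordinates $(x_1,x_2)$ and a unit vector field on an open subset of $\SM^2$. They give coordinates $(x_1,x_2,w=e^{i\theta})$ on $U$. Since $\alpha_s$ is admissible, the form $\lambda:=\Lambda_s^*\alpha_s$ can be written as
$$
\lambda\;=\;w^{-1}\,(q_1\,\dd x_1+q_2\,\dd x_2+q_3\,\dd w)\;=\;w^{-1}(q_1\,\dd x_1+q_2\,\dd x_2)+iq_3\,\dd\theta\ ,
$$
where the $q_j$ extend holomorphically to $|w|<1$. The relation $B^*\lambda=-\lambda$ shows that $q_1,q_2$ are even in $w$ and that $q_3$ is odd.

By (b), $\lambda$ is real. The real function $iq_3$ has only positive Fourier indices, so it vanishes. The real functions $w^{-1}q_1$ and $w^{-1}q_2$ have only odd indices, all at least $-1$, so only the indices $\pm1$ occur. Therefore
$$
\lambda\;=\;\cos\theta\,\omega_1+\sin\theta\,\omega_2\ ,
$$
with real-analytic $1$-forms $\omega_1,\omega_2$ on the base. For small $s$ they are linearly independent. The metric $g_s:=\omega_1^2+\omega_2^2$ does not depend on the choices, and $\lambda$ is its Liouville form under the linear map which sends $v_\theta$ to the $g_s$-dual of $\cos\theta\,\omega_1+\sin\theta\,\omega_2$.

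By (a) and \eqref{killing}, $\Lambda_s^*F$ is a Killing tensor of $g_s$. Finally, $\lambda$ and $\Lambda_s^*F$ are real and are pull-backs of $A$-real objects by an $A$-equivariant map. So they are $A$-invariant.
\end{proof}

\section{Deformations of Killing tensors}

We can now prove our main result. Recall that $P$ is an arbitrary simple Killing $p$-tensor of the round sphere, and that $\cH_0$ has finite codimension in $\cH$.

\begin{ath}\label{main}
Let $E$ be any finite-dimensional subspace of $\cH_0$. For $h\in E$ close to $0$ there are real-analytic metrics $g_h$ on $\SM^2$ with Killing $p$-tensors $K_h$, depending analytically on $h$ and invariant under the antipodal map, such that
$$
g_h\;=\;(1+2h)\,g_0+O(|h|^2)\qquad\hbox{and}\qquad K_0\;=\;P\ .
$$
Moreover, there is an analytic diffeomorphism from $U$ to the unit tangent bundle of $g_h$ which carries the function $P(\ell)$ to $K_h$.
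\end{ath}
\begin{proof}
We apply Proposition \ref{linear} to a basis of $E$, and obtain $V$ and $\beta$ depending linearly on $h\in E$. The forms $\alpha_h:=\alpha+\beta$ are admissible and satisfy condition (a) of Proposition \ref{discs}. In order to obtain (b) we use Moser's trick \cite{moser}.

Write $V=V_1+iV_2$, where $V_1$ and $V_2$ are real polynomial vector fields on $U$. Since $F$ and $V(F)$ are real on $U$, we have $V_2(F)=0$. Correspondingly $\beta=\beta_1+i\beta_2$, with
\begin{equation}\label{beta}
\beta_1\;=\;h\alpha-\cL_{V_1}\alpha,\qquad \beta_2\;=\;-\cL_{V_2}\alpha\ ,
\end{equation}
and $\dd F\wedge\dd\beta_j=0$ for $j=1,2$. We extend these objects holomorphically to $\cZ\setminus D$. Since $V$ is $A$-real and $A$ is antiholomorphic, the fields $V_1$ and $iV_2$ are $A$-real.

For small $h$ and $t\in[0,1]$, the forms
$$
\sigma_t\;:=\;\alpha+\beta_1+it\beta_2
$$
are holomorphic contact forms on a fixed neighbourhood of $U$. They satisfy $\dd F\wedge\dd\sigma_t=0$, so their Reeb fields $R_t$ annihilate $F$. Contracting $\dd F\wedge\dd\alpha=0$ with $V_2$ gives
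\begin{equation}\label{V2}
\dd F\wedge(V_2\lr\dd\alpha)\;=\;0\ .
\end{equation}
Hence $V_2\lr\dd\alpha$ vanishes on $R_t$ wherever $\dd F\neq0$, and thus everywhere by continuity. Since $\sigma_t$ is a contact form, there is then a unique holomorphic vector field $W_t$ with
\begin{equation}\label{W}
\sigma_t(W_t)\;=\;i\,\alpha(V_2),\qquad W_t\lr\dd\sigma_t\;=\;i\,V_2\lr\dd\alpha\ .
\end{equation}
By Cartan's formula, $\cL_{W_t}\sigma_t=-i\beta_2=-\partial_t\sigma_t$. Contracting $\dd F\wedge\dd\sigma_t=0$ with $W_t$ and using \eqref{V2} gives $W_t(F)=0$. By uniqueness, $W_t$ is $B$-invariant and $A$-real.

For small $h$, the flow of $W_t$ is defined up to time $1$ on a fixed neighbourhood of $U$. Its time $1$ map $\f_h$ commutes with $A$ and $B$, and satisfies
\begin{equation}\label{real}
\f_h^*\alpha_h\;=\;\alpha+\beta_1,\qquad \f_h^*F\;=\;F\ .
\end{equation}
Both right-hand sides are real on $U$. Proposition \ref{discs} now gives the metrics $g_h$. Their Liouville forms are $\Gamma_h^*(\alpha+\beta_1)$, and their Killing tensors are $K_h:=F\circ\Gamma_h$. This also proves the last assertion.

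It remains to compute the first variation, which we denote by a dot. From \eqref{W} we get $\dot\f=iV_2$. Hence
$$
\dot\Lambda\;=\;\dot\Gamma+iV_2\;=\;V+T\ ,
$$
where $T:=\dot\Gamma-V_1$ is a real vector field on $U$. Consider the components of these fields along a fibre, in the coordinates $(z_1,z_2,-i\log w)$. Those of $\dot\Lambda$ extend holomorphically to the unit disc by \eqref{disc}. So do those of $V$, because $V$ is tangent to $D$. The components of $T$ are therefore real and extend holomorphically, so they are constant.

This means that $T$ commutes with the rotation of the fibres. It thus projects to an analytic vector field $\xi_h$ on $\SM^2$, which is linear in $h$ and invariant under the antipodal map. By \eqref{beta}, the variation of the Liouville form is
$$
\beta_1+\cL_{\dot\Gamma}\alpha\;=\;h\alpha+\cL_T\alpha\ ,
$$
so $\dot g=2hg_0+\cL_{\xi_h}g_0$. Pulling back $g_h$ and $K_h$ by $\exp(-\xi_h)$ completes the proof.
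\end{proof}

\begin{ere}
The tensor $2hg_0$ is a Lie derivative of $g_0$ only if $h$ is the restriction of a linear function. Since the elements of $\cH$ are even, no non-zero direction of $E$ is tangent to the orbit of the diffeomorphism group. The dimension of $E$ can be taken arbitrarily large.
\end{ere}

\begin{ere}
The passage from $\cH$ to $\cH_0$ comes from the method, which keeps the real and complex critical values of $F$ fixed. We do not know whether every element of $\cH$ is tangent to an actual deformation.
\end{ere}

\section{Examples of surfaces with irreducible Killing tensors}

In this section we determine all Killing tensors of the metrics $g_h$. We fix a non-zero regular value $a_0$ in the range of $P$ on $\SM^2$. Let $\cH_1\subset\cH_0$ be the subspace of those $h$ for which the polynomial $\Psi$ in $\hat h=\Psi(F)$ satisfies $\Psi(a_0)=\Psi'(a_0)=0$. It still has finite codimension in $\cH$.

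\begin{ath}\label{algebra}
In Theorem \ref{main}, assume that $E\subset\cH_1$ and that $h\in E$ is small and non-zero. Then the geodesic flow of $g_h$ has invariant tori with dense orbits, and the algebra of Killing tensors of $g_h$ is the polynomial algebra $\RM[g_h,K_h]$.
\end{ath}
\begin{proof}
By \eqref{real}, the geodesic flow of $g_h$ is conjugate to the Reeb flow of $\sigma:=\alpha+\beta_1$ on $U$, and $K_h$ corresponds to $F$. Choose a compact interval $I$ of regular values around $a_0$, and a smooth family of connected components of the curves $\{P=a\}\subset\SM^2$, $a\in I$. Their preimages under $\ell$ are tori $T_a\subset U$, which are invariant under the Reeb flows of $\alpha$ and of $\sigma$.

Since $\dd F\wedge\dd\sigma=0$, the restriction of $\sigma$ to $T_a$ is closed. Let $I_1(a)$ and $I_2(a)$ be its periods on a basis of $H_1(T_a,\mathbb Z)$ whose first element is an orbit of $X$. In product coordinates $I\times T^2$ we have $\dd\sigma=\dd a\wedge\eta_a$, where $\eta_a$ is a nowhere vanishing closed $1$-form on $T_a$ with periods $I_1'(a)$ and $I_2'(a)$. The Reeb field of $\sigma$ spans $\ker\eta_a$.

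The form $\cL_{V_1}\alpha=\dd(\alpha(V_1))+V_1\lr\dd\alpha$ integrates to zero over the orbits of $X$. So \eqref{beta} gives
$$
I_1(a)\;=\;2\pi\,(1+\Psi(a))\ .
$$
For $h=0$ we have $I_1'=0$, and therefore $I_2'$ has no zeros on $I$. The latter remains true for small $h$. The rotation number of the Reeb flow on $T_a$ is thus, up to sign,
$$
r(a)\;=\;\frac{2\pi\,\Psi'(a)}{I_2'(a)}\ .
$$
Since $h\neq0$ and $\Psi(a_0)=0$, the polynomial $\Psi$ is not constant. So $r$ is an analytic function which vanishes at $a_0$ but not identically. It is then irrational on a dense subset of $I$, and the corresponding tori carry dense orbits.

Now let $G$ be any Killing tensor of $g_h$. By continuity, $G$ is constant on each of the tori corresponding to $a\in I$. Hence $\dd G\wedge\dd K_h=0$ on a non-empty open set. The Killing equation is of finite type \cite{thompson} and $g_h$ is analytic, so $G$ is analytic, and $\dd G\wedge\dd K_h=0$ everywhere.

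For small $h$, the component $(K_h)_{-p}$ is $C^1$-close to $F_{-p}$. It therefore has exactly $2p$ zeros, all non-degenerate. By Lemma \ref{dependent} we get $G=\sum c_jK_h^j$ on the unit tangent bundle, with real coefficients $c_j$. If $G$ has rank $k$, comparing degrees and parities shows that $c_j=0$ unless $k-jp$ is even and non-negative. Thus $G$ is a polynomial in $g_h$ and $K_h$. Finally, $g_h$ and $K_h$ are algebraically independent, because $K_h$ is not constant on the unit tangent bundle.
\end{proof}

Simple Killing tensors exist in every rank by Example \ref{simple}. Moreover $g_h$ and $K_h$ descend to $\RP^2$, and Killing tensors on $\RP^2$ lift to $\SM^2$. We thus obtain:

\begin{ecor}\label{every}
For every $p\ge1$ there are real-analytic metrics on $\SM^2$ and on $\RP^2$, arbitrarily close to the round metric, which are not Zoll and whose algebra of Killing tensors is freely generated by the metric and one Killing $p$-tensor. In particular, the only Killing tensors of rank less than $p$ are the constant multiples of the powers of the metric.
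\end{ecor}

The last assertion of Theorem \ref{main} shows that the Liouville foliations of these metrics can be arbitrarily complicated.

\begin{ecor}\label{foliation}
Let $\phi$ be a Morse function on $\RP^2$ with distinct critical values, viewed as an even function on $\SM^2$. Then there is a metric on $\SM^2$ as in Corollary \ref{every}, for some even $p$, such that the decomposition of its unit tangent bundle into level sets of the generator $K$ is diffeomorphic to the decomposition of $U$ into level sets of $\phi\circ\ell$.
\end{ecor}
\begin{proof}
By Example \ref{simple} and the Weierstrass theorem, $\phi$ can be approximated in the $C^\infty$ topology by simple homogeneous polynomials $P$ of even degree. Morse functions with distinct critical values are stable. So for $P$ close to $\phi$ we have $P=\chi\circ\phi\circ\psi$, where $\chi$ is a diffeomorphism of $\RM$ and $\psi$ is a diffeomorphism of $\SM^2$ isotopic to the identity. Such a $\psi$ lifts to the circle bundle $\ell:U\to\SM^2$. The claim follows from Theorems \ref{main} and \ref{algebra}.
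\end{proof}

\end{document}
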